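\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{prob}{\textbf{Problem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\ee}{\mathsf e}
\newcommand{\lsm}{\lesssim}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\I}{\infty}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[The 2D septic NLS at critical regularity]{Global well-posedness and scattering for the defocusing 2D septic NLS at the critical regularity}
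\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing equation
\[
i\partial_tu+\Delta u=|u|^6u
\]
on $\R^2$ is globally well-posed in its critical space $\dot H^{2/3}$, and that all solutions with data in $H^{2/3}$ scatter. No symmetry, smallness or a priori bound is assumed.

Wang \cite{Wang} obtained global well-posedness and scattering in $H^s$ for $s>2/3$ and left the endpoint open. We reach it by keeping a truncated energy almost conserved for a sub-exponentially long time. The main point is to measure the decay of the solution in the temporal frequency, which is the square of the spatial frequency for a free wave.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i\partial_tu+\Delta u=|u|^pu,\qquad u(0)=u_0,
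\end{equation}
for $u:\R\times\R^d\to\mathbb C$. Smooth solutions conserve the mass and the energy,
\[
M(u)=\int|u|^2\,dx,\qquad E(u)=\int|\nabla u|^2+\frac2{p+2}|u|^{p+2}\,dx.
\]
The scaling $u\mapsto\la^{2/p}u(\la^2t,\la x)$ preserves the equation and the $\dot H^{s_c}$-norm, where $s_c=\frac d2-\frac2p$. When $0<s_c<1$, the equation is locally well-posed in $H^{s_c}$ \cite{CW}, but no known conservation law controls the critical norm. The following question goes back to Bourgain \cite{Bou00}.

\begin{prob}
Let $0<s_c<1$. Is the solution of \eqref{nls} global for every $u_0\in H^{s_c}$?
\end{prob}

Chen, Shen, Su, Wu and Zhao \cite{CSSWZ} recently answered it for the 3D cubic equation with radial data. For general data, Su and Zhao \cite{SZ} treated the 3D cubic equation, and Wang \cite{Wang} the algebraic equations in 2D, in the range $s>s_c$. We settle the endpoint for the 2D septic equation, where $s_c=\frac23$.

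\begin{thm}\label{main}
Let $d=2$, $p=6$ and $u_0\in\dot H^{2/3}(\R^2)$. Then \eqref{nls} has a unique solution $u\in C(\R;\dot H^{2/3})\cap L^{24}_{\rm loc}(\R;L^8)$, and it depends continuously on $u_0$. If $u_0\in H^{2/3}(\R^2)$, then $u\in L^{24}(\R;L^8)$ and there are $u_\pm\in H^{2/3}$ such that
\[
\lim_{t\to\pm\I}\|u(t)-e^{it\Delta}u_\pm\|_{H^{2/3}}=0.
\]
\end{thm}

\begin{remark}
The theorem has the following limits.
\begin{enumerate}
\item Our bounds depend on $u_0$ and not only on its norm. We do not prove scattering for data of infinite mass.
\item The septic power is the lowest one that the argument reaches. We obtain frequency decay like $\exp(-|\xi|^{0.7})$, and any exponent above $\frac23$ suffices. The quintic equation would need the exponent $1$, and we leave it open.
\end{enumerate}
\end{remark}

\subsection{Historical background}
\subsubsection{Above the critical regularity}
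Scattering in $H^1(\R^2)$ is due to Nakanishi \cite{Nak}. Work below the energy space began with Bourgain's high-low decomposition \cite{Bou98} and the $I$-method \cite{CKSTT}. For the 2D septic equation, Colliander, Grillakis and Tzirakis \cite{CGT} proved scattering for $s>\frac89$. The range $s>\frac23$ was obtained by Dodson \cite{Dod} for radial data, using long-time Strichartz estimates, and by Wang \cite{Wang} in general.

Both \cite{SZ} and \cite{Wang} pair a fast wave with the energy density of the low frequencies. Our Lemma \ref{smoothing} is a version of the directional identity of Su and Zhao, and Section \ref{sec:poly} is an induction on frequency of the kind used in \cite{Dod,SZ}.

\subsubsection{At the critical regularity}
Kenig and Merle \cite{KM} proved scattering for the 3D cubic equation under the assumption that the critical norm stays bounded; see Yu \cite{Yu} for the 2D quintic equation. The assumption was removed for the radial 3D cubic equation in \cite{CSSWZ}.

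We take two ideas from \cite{CSSWZ}. The first is that a pigeonhole choice of the cutoff gains a logarithm, which is enough if frequencies decay exponentially. The second is the approximation by a contraction in Section \ref{sec:space}. The decay in \cite{CSSWZ} relies on the localization of radial solutions at the origin, so we need a different mechanism.

\subsection{Ideas of proof}
After rescaling, we must control $E(P_{\le N}u)$ for a time $\exp(N^{2/3+})$. The usual induction loses a constant factor in frequency and gains a power of $N$ at each step, so it stops at the time $\exp(c\log^2N)$.

$\bullet$ \textit{Temporal frequency.} We show that the part of $u$ with temporal frequency above $\mu_j=j^{20/7}$ has bounded spacetime norms on intervals of length $2^j$. We pay for the nonlinear interactions with the concavity of $\mu^{7/20}$, as in product estimates in Gevrey classes (see for instance \cite{BM}). On the paraboloid, $\mu^{7/20}=|\xi|^{0.7}$.

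$\bullet$ \textit{A sharp speed of propagation.} The energy of the frequencies below $\mu$ moves with speed at most $2\sqrt\mu+O(1)$. Hence a wave of level $j$ outruns the energy of level $j-1$, although $\mu_j/\mu_{j-1}\to1$.

$\bullet$ \textit{Radiation does not refocus.} To estimate a product of two high frequency waves, we need pointwise decay. Radiation emitted long ago is small by the dispersive estimate. For recent radiation we apply local smoothing in the direction of propagation, and half a power of the Galilean vector field in the transverse direction.

$\bullet$ \textit{Exceptional times.} The free evolution of the data may focus. We record this in a measure $\nu$ of mass $N^{O(1)}$, which costs only $N^{O(1)}$ subintervals. The usual induction removes that loss.

\subsection{Organization of the paper}
Section \ref{sec:prel} contains the linear tools. Section \ref{sec:energy} reduces the almost conservation law to a long-time estimate, which is proved in Section \ref{sec:long}. Theorem \ref{main} is deduced in Section \ref{sec:end}.

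\section{Preliminaries}\label{sec:prel}
\subsection{Basic notation}
We write $\LL=i\partial_t+\Delta$ and
\[
F(w)=|w|^6w,\quad F'(w)h=4|w|^6h+3|w|^4w^2\bar h,\quad \ee(w)=|\nabla w|^2+\tfrac14|w|^8.
\]
The norm of $L^r(\R^2)$ is $\|\cdot\|_r$. We abbreviate $L^q_tL^r_x(I\times\R^2)$ to $L^qL^r(I)$, and to $L^q(I)$ if $q=r$. The variables dual to $(t,x)$ are $(\tau,\xi)$, so that free waves have $\tau=-|\xi|^2$. The \emph{spectrum} of a function is the support of its Fourier transform.

The smooth radial multiplier $P_{\le H}$ equals $1$ for $|\xi|\le H$ and $0$ for $|\xi|\ge2H$. We put $P_{>H}=1-P_{\le H}$, $u_{\le H}=P_{\le H}u$, $u_{>H}=P_{>H}u$ and $u_H=u_{\le H}-u_{\le H/2}$. The numbers $H,\la,N$ are dyadic, and $N$ is large. A function is \emph{band-limited} if its spectrum lies in $|\xi|\lsm N$.

On $\R^n$, $n=2,3$, fix $\phi$ with spectrum in the ball of radius $\frac12$ such that
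\[
\phi(z)\sim\jb z^{-3},\qquad|\nabla\phi|\lsm\phi,\qquad\int\phi^2=1.
\]
One may convolve $\jb z^{-3}$ with a suitable nonnegative Schwartz function. We write $[G]=\phi^2*G$. This average annihilates frequencies larger than $1$. It is taken in $x$ in Sections \ref{sec:prel} and \ref{sec:energy}, and in $(t,x)$ in Section \ref{sec:long}. For a unit vector $\om$ and $e\ge0$, let
\[
e_\om(x)=\int_\R e(x+\sigma\om^\perp)\,d\sigma.
\]
The fundamental theorem of calculus gives
\begin{equation}\label{line}
|w|^5\lsm\ee(w)_\om.
\end{equation}

A weight $W$ is \emph{moderate} if $W(z+z')\lsm\jb{z'}^CW(z)$. A Fourier multiplier whose symbol is bounded together with all its derivatives is bounded on $L^2(W)$, as one sees by cutting into unit cubes. This holds also for $\ell^2$-valued symbols. In particular, if $\{P_n\}_{n\in\mathbb Z^2}$ is a smooth partition into unit frequency squares, then
\begin{equation}\label{orth}
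\sum_n\|P_nG\|_{L^2(W)}^2\sim\|G\|_{L^2(W)}^2.
\end{equation}

\subsection{Useful lemmas}
The maximal function $G^*(x)=\sup_y\jb y^{-2}|G(x+y)|$ is moderate.

\begin{lem}\label{maximal}
If $G$ has spectrum in $|\xi|\lsm H$ with $H\ge1$, and $2\le r\le q\le\I$, then $\|G^*\|_q\lsm H^{2/r}\|G\|_r$. If $w$ is band-limited, $E(w)\le(\log N)^{-4}$ and $e=[\ee(w)]$, then $(w^*)^5\lsm e_\om$ for every $\om$.
\end{lem}
\begin{proof}
The first claim is Bernstein's inequality on unit squares. For the second, \eqref{line} and Jensen's inequality give $|w_{\le1}|^5\lsm e_\om$. For $H\ge2$, Cauchy--Schwarz gives $|w_H|^2\lsm e$, whence $|w_{>1}|^5\lsm(\log N)^5E(w)^{3/2}e\lsm e_\om$. It remains to use $e_\om(x+y)\lsm\jb y^6e_\om(x)$.
\end{proof}

We use two known facts about \eqref{nls} with $d=2$, $p=6$.

\begin{lem}[Local theory, \cite{CW,Tao}]\label{local}
For $u_0\in\dot H^{2/3}$ there is a unique maximal solution in $C_t\dot H^{2/3}\cap L^{24}_{t,\rm loc}L^8_x$. It depends continuously on $u_0$ in these norms on compact subintervals of its lifespan, and it continues as long as its $L^{24}L^8$-norm is finite. If $u_0\in H^{2/3}$ and this norm is finite on $[0,\I)$, then $u$ scatters forward in $H^{2/3}$. Data in $H^\I$ give global solutions in $C_tH^\I$.
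\end{lem}

\begin{lem}[Interaction Morawetz estimate, \cite{CGT,PV}]\label{morawetz}
Smooth solutions satisfy $\|u\|_{L^4L^8(I)}^4\lsm\|u\|_{L^\I L^2(I)}^2\|u\|^2_{L^\I\dot H^{1/2}(I)}$.
\end{lem}

\subsection{Linear Schr\"odinger equations}
We use the Strichartz estimates for the pairs $(\I,2)$ and $(\frac83,8)$. The pair $(2,\I)$ is available for band-limited functions with the loss $\ell_I=\log(N\jb{|I|})$. Indeed, the kernel of the band-limited propagator is $O(\min\{N^2,|t|^{-1}\})$, and one applies Young's inequality, $TT^*$ and the Christ--Kiselev lemma.

\begin{defn}
A density $e\ge0$, moderate in $x$, is \emph{transported with speed $2c$ on $I$} if
\[
\partial_te+\nabla\cdot p=s,\quad|p|\le2ce+r,\quad\|e\|_{L^\I L^1(I)}+\|s\|_{L^1(I)}+\|r\|_{L^1(I)}\le1.
\]
\end{defn}

\begin{lem}[Local smoothing]\label{smoothing}
Let $e$ be transported with speed $2c$ on $I$. Let $\gamma\ge1$, and let $z$ have spectrum in $\xi\cdot\om\ge c+1+\gamma$. Then for $t_1\in I$,
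\[
\|z\|_{L^\I L^2(I)}^2+\gamma\|e_\om^{1/2}z\|_{L^2(I)}^2\lsm\|z(t_1)\|_2^2+\|z\,\LL z\|_{L^1(I)}.
\]
\end{lem}
\begin{proof}
We have $\partial_t|z|^2+2\nabla\cdot\im(\bar z\nabla z)=2\im(\bar z\LL z)$, which bounds the first term. Take $\om=(1,0)$ and a nonzero real Schwartz function $\psi$ with spectrum in $[-1,1]$. Put $\Psi(y)=\int_{-\I}^y\psi^2$ and
\[
\sigma(t,x)=\int\Psi(x_1-y_1)e(t,y)\,dy.
\]
Then $0\le\sigma\lsm1$, $\partial_1\sigma\gtrsim e_\om$ and $\partial_t\sigma\ge-2c\,\partial_1\sigma-C(\|s(t)\|_1+\|r(t)\|_1)$. The function $\psi(x_1-y_1)z$ has spectrum in $\xi_1\ge c+\gamma$, so by Plancherel's theorem
\[
\int\partial_1\sigma\,\im(\bar z\partial_1z)\,dx\ge(c+\gamma)\int\partial_1\sigma\,|z|^2\,dx.
\]
Integrating $\frac d{dt}\int\sigma|z|^2dx$ over $I$ finishes the proof.
\end{proof}

\begin{cor}\label{duhamel}
Let $e$ be as above and $\LL z=G_0+G_1+G_2+G_3$, where all these functions have spectrum in $\xi\cdot\om\ge c+3$. With norms taken on $I$, put
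\[
\mathcal N=\|z(\inf I)\|_2+\|G_0\|_{L^1L^2}+\|e_\om^{-1/2}G_1\|_{L^2}+\|G_2\|_{L^{8/5}L^{8/7}}+\ell_I\|G_3\|_{L^2L^1}.
\]
If $G_3=0$, then $\|z\|_{L^\I L^2}+\|z\|_{L^{8/3}L^8}+\|e_\om^{1/2}z\|_{L^2}\lsm\mathcal N$. If all the functions are band-limited, then $\|e_\om^{1/2}z\|_{L^2}+\ell_I^{-2}\|z\|_{L^2L^\I}\lsm\mathcal N$.
\end{cor}
\begin{proof}
We treat the five inputs separately. For all but $G_1$, the Strichartz estimates bound the unweighted norms and $\|z\LL z\|_{L^1}$, and Lemma \ref{smoothing} then bounds the weighted norm. For $G_1$, the lemma and Cauchy--Schwarz bound the $L^\I L^2$-norm and the weighted norm. The other norms follow by duality from the cases $G_2,G_3$ with time reversed. Here the test function is first cut off smoothly to $\xi\cdot\om\ge c+2$, which costs $O(1)$ on $L^{8/7}$ and $O(\log N)$ on band-limited functions in $L^1$.
\end{proof}

\subsection{A transverse vector field}
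Fix a \emph{vertex} $(t_0,a)\in\R^2$. On functions of one variable $y$, define
\[
\Lambda(t)=e^{i(t-t_0)\partial_y^2}\big(1+N^{-2}((y-a)^2-\partial_y^2)\big)^{1/4}e^{-i(t-t_0)\partial_y^2}.
\]
This operator commutes with $i\partial_t+\partial_y^2$, and $\Lambda\ge1$.

\begin{lem}\label{vector}
Let $\jb{t-t_0}\le e^N$. With norms taken in $y\in\R$,
\begin{gather}
\|\Lambda(t)^{-1}G(\cdot-y')\|_2\lsm\jb{(t',y')}\|\Lambda(t-t')^{-1}G\|_2,\label{L1}\\
\|\Lambda(t)^{-1}(VG)\|_2\lsm\log^{1/2}(2+|t-t_0|)\,\|V\|_{W^{1,\I}\cap\dot H^{1/2}}\|\Lambda(t)^{-1}G\|_2.\label{L2}
\end{gather}
If $G$ is band-limited, then
\begin{equation}\label{L3}
\|\Lambda(t)^{-1}G\|_2\lsm N^2\jb{t-t_0}^{-1/2}\|G\|_1,\qquad|G(a)|\lsm N\|\Lambda(t_0)^{-1}G\|_2.
\end{equation}
\end{lem}
\begin{proof}
We have $\Lambda^4=1+N^{-2}(J^2-\partial_y^2)$ with $J=y-a+2i(t-t_0)\partial_y$. A translation by $(t',y')$ changes this quadratic form by a factor $O(\jb{(t',y')}^2)$. Operator monotonicity of the square root and duality give \eqref{L1}.

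The domain of $(y^2-\partial_y^2)^{1/4}$ is $H^{1/2}\cap L^2(|y|dy)$. Moreover $J=2i(t-t_0)e^{i\varphi}\partial_ye^{-i\varphi}$ with $\varphi=(y-a)^2/4(t-t_0)$; see \cite{GOV} for this classical device. Hence, for $t\ne t_0$,
\[
\|\Lambda f\|_2\sim\|f\|_{(1/N)}+\|e^{-i\varphi}f\|_{(|t-t_0|/N)},\qquad\|g\|_{(\beta)}^2:=\|g\|_2^2+\beta\|g\|_{\dot H^{1/2}}^2.
\]
By Cauchy--Schwarz in frequency,
\[
\beta^{1/2}\|g_{\le1}\|_\I\lsm\log^{1/2}(2+\beta)\|g\|_{(\beta)},\qquad\beta^{1/2}\|g_{>1}\|_{H^{1/2}}\lsm\|g\|_{(\beta)}.
\]
For $g_{\le1}$ use $\|Vg\|_{\dot H^{1/2}}\lsm\|V\|_\I\|g\|_{\dot H^{1/2}}+\|V\|_{\dot H^{1/2}}\|g\|_\I$, and for $g_{>1}$ use that Lipschitz functions act on $H^{1/2}$. This gives the dual form of \eqref{L2}. The same two bounds give $\|f\|_{L^\I+L^2}\lsm N\jb{t-t_0}^{-1/2}\|\Lambda f\|_2$, and duality with Bernstein's inequality gives the first part of \eqref{L3}. For the second part, pair $G$ with a reproducing kernel of width $1/N$ centered at $a$.
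\end{proof}

\section{Almost conservation of the energy}\label{sec:energy}
\subsection{High-low decomposition}
Let $u$ solve \eqref{nls} with $u(0)\in H^\I$, and set
\[
U=u_{\le N},\qquad v=u_{>N},\qquad\eta=N^{-1/200}.
\]

\begin{prop}[A priori estimate]\label{apriori}
There is $\delta>0$ such that the following holds for all large $N$. If
\begin{equation}\label{data}
E(U(0))+N^2\|v(0)\|_2^2\le N^{-1/80},\qquad\|v(0)\|_{\dot H^{2/3}}\le\delta,
\end{equation}
then on $[0,\exp(N^{0.69})]$ we have $E(U)\le1$ and $\|v\|_{L^\I\dot H^{2/3}}+\|v\|_{L^{24}L^8}\le1$.
\end{prop}

Define
\[
\|G\|_{X(I)}=\|G\|_{L^{8/3}L^8(I)}+\|(U^*)^{5/2}G\|_{L^2(I)},\qquad B(\la;I)=\max_{\la\le H\le N}\frac H\eta\|u_{>H}\|_{X(I)},
\]
and let $X^*=L^{8/5}L^{8/7}+(U^*)^{5/2}L^2$. We choose constants $K\gg1\gg\delta_1\gg\delta$ in this order. The implicit constants of this section do not depend on them. Until the end of Section \ref{sec:long}, we assume that $T\le\exp(N^{0.69})$ and that on $[0,T]$
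\begin{equation}\label{boot}
E(U)\le\eta^2,\quad\|v\|_{L^\I L^2}\le\frac\eta N,\quad\|v\|_{L^{24}L^8}\le\delta_1,\quad B\Big(\frac N{128};[0,T]\Big)\le2K.
\end{equation}
By continuity, it suffices to improve these bounds. They imply
\begin{equation}\label{basic}
\|U^*\|_8+\|U^*\|_\I\lsm\eta^{1/4},\qquad\|u_{>H}\|_2\lsm\eta/H\quad(1\le H\le N).
\end{equation}
All intervals in this section lie in $[0,T]$.

\begin{lem}\label{flux}
Let $1\le\la\le N/128$, $w=u_{\le128\la}$ and $\kappa(x)=\la^2\jb{\la x}^{-100}$. Then $\LL w=F(w)+R_1+R_2$, where $R_1$ has spectrum in $|\xi|\ge100\la$ and
\begin{equation}\label{R}
\begin{gathered}
|R_1|\lsm(U^*)^6\,\kappa*|u_{>\la}|,\qquad\|R_1\|_1\lsm\|(U^*)^{5/2}u_{>\la}\|_2,\\
|R_2|\lsm\kappa*\big((U^*)^5|u_{>\la}|^2+|v|^7\mathbf 1_{|v|>U^*}\big).
\end{gathered}
\end{equation}
The density $e=[\ee(w)]$ satisfies $\partial_te+\nabla\cdot p=s$ with $|p|\lsm\la e$ and
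\begin{equation}\label{source}
\|s\|_{L^1(I)}\lsm(\eta^{1/4}+\delta_1^6)\,\eta^2B(\la;I)^2.
\end{equation}
\end{lem}
\begin{proof}
Let $P=P_{\le128\la}$, and expand $R=PF(u)-F(Pu)$ about $u_{\le\la}$. The terms of order zero cancel. The linear term is the commutator $R_1=[P,F'(u_{\le\la})]u_{>\la}$, which has the stated spectrum and pointwise bound. Its $L^1$ bound follows from the mean value theorem, since $|\nabla F'(u_{\le\la})|\lsm(U^*)^5|\nabla u_{\le\la}|$. The bound for the remainder $R_2$ follows from Taylor's formula and $|u_{\le\la}|+|w|\lsm U^*$. The gradients of $R_1$ and $R_2$ obey the same pointwise bounds with a factor $\la$.

Differentiating $\ee(w)$, we find
\[
p=2\big[\im\big((\Delta w-F(w))\nabla\bar w\big)\big],\qquad s=2\big[\im\big(\nabla\bar w\cdot\nabla R+\overline{F(w)}R\big)\big].
\]
Since $[|\Delta w|^2]\lsm\la^2e$, we have $|p|\lsm\la e$. In the terms with $R_1$ we may subtract $\nabla u_{\le\la}$ from $\nabla w$ and $F(u_{\le\la})$ from $F(w)$, by the separation of the spectra. Thus
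\[
\|s\|_{L^1(I)}\lsm\la^2\int_I\!\int(U^*)^6|u_{>\la}|^2+|v|^8\,dx\,dt,
\]
and H\"older's inequality gives \eqref{source}.
\end{proof}

\subsection{Removing polynomial losses}\label{sec:poly}
\begin{lem}\label{linear}
There is a dyadic constant $C_1\ge128$ with the following property. Let $1\le\la\le N/128$ and $B(\la;I)\le\eta^{-1/2}$. If $z$ has spectrum in $|\xi|\ge C_1\la$, then
\[
\|z\|_{L^\I L^2(I)}+\|z\|_{X(I)}\lsm\|z(\inf I)\|_2+\|\LL z\|_{X^*(I)}.
\]
If $z$ is band-limited, the right side also bounds $\ell_I^{-2}\|z\|_{L^2L^\I(I)}$.
\end{lem}
\begin{proof}
The density $e$ of Lemma \ref{flux} is transported with speed $O(\la)$. By Lemma \ref{maximal}, $(U^*)^5\lsm e_\om+\zeta^5$ with $\zeta=(U-w)^*$, and
\[
\|\zeta\|_{L^{20}L^{20/3}}\lsm\sum_{128\la<H\le N}H^{9/10}\|u_H\|_{L^{20}L^{20/9}}\lsm\sum_{H\ge1}H^{-1/10}\lsm1.
\]
Hence multiplication by $\zeta^{5/2}$ maps $L^{8/3}L^8$ to $L^2$, and $L^2$ to $L^{8/5}L^{8/7}$. Split $z$ into eight angular sectors. The corresponding multipliers are bounded on $L^{8/7}$ and on $L^2(e_\om^{-1})$, and Corollary \ref{duhamel} applies to each piece.
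\end{proof}

\begin{lem}\label{merge}
For every $D$ there is $C_D$ such that $B(\la;I)\le N^D$ implies $B(C_D\la;I)\le K$ whenever $1\le\la\le N/C_D$. Moreover, there is $\la_D$ such that $B(\la_D;I)\le K$ whenever $|I|\le N^D$.
\end{lem}
\begin{proof}
Suppose first that $B(\la;I)\le\eta^{-1/4}$, and let $C_1\la\le H\le N$. We have $P_{>H}F(u_{\le H/128})=0$ and
\[
|F(u)-F(u_{\le H/128})|\lsm(U^*)^6|u_{>H/128}|+|v|^7.
\]
Lemma \ref{linear} therefore gives
\[
B(C_1\la;I)\le C\big(1+\eta^{1/4}B(\la;I)+\delta_1^6K\big)\le K,
\]
if $K$ is large and $\delta_1$ is small. In general, cut $I$ into at most $N^{3D+1}$ intervals on which $B(\la;\cdot)\le K$. By the above, we may merge groups of $\lfloor\eta^{-1/4}/K\rfloor$ adjacent intervals at the cost of multiplying $\la$ by $C_1$. After $O_D(1)$ steps one interval is left. The second claim follows because $B(1;I)\le N^2$ on unit intervals.
\end{proof}

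\subsection{Energy estimate}
Fix a dyadic $\la_*\sim N^{0.995}$. The following is the main estimate of the paper.

\begin{prop}[Long-time estimate]\label{long}
There is an absolute constant $D$ such that \eqref{boot} implies $B(2\la_*;[0,T])\le N^D$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{apriori} assuming Proposition \ref{long}]
By Lemma \ref{merge}, we have $B(N/C_1;[0,T])\le K$. This improves the last bound in \eqref{boot}. Since $\frac d{dt}E(U)=\int s\,dx$ for $\la=N/128$, \eqref{source} and \eqref{data} improve the first.

Lemma \ref{linear} now applies on $[0,T]$ to frequencies $|\xi|\ge N$. For $H\ge2N$,
\[
|F(u)-F(u_{\le H/128})|\lsm(U^*+|v|+|v_{\le H/128}|)^6|u_{>H/128}|.
\]
Hence $x_H=\|u_H\|_{L^\I L^2}+\|u_H\|_X$ satisfies
\[
x_H\lsm\|u_H(0)\|_2+(\eta^{1/4}+\delta_1^6)\|u_{>H/128}\|_X.
\]
We multiply by $H^{2/3}$, take the $\ell^2$-norm and absorb the last term, up to the contribution $O(N^{-1/3})$ of the frequencies below $N$. This gives $\|H^{2/3}x_H\|_{\ell^2}\lsm\delta$. By Bernstein's inequality and Littlewood--Paley theory,
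\[
\|v\|_{L^\I\dot H^{2/3}}+\|v\|_{L^{24}L^8}\lsm\delta\ll\delta_1.
\]
In the same way, $\|v\|_{L^\I L^2}\lsm\|v(0)\|_2+(\eta^{1/4}+\delta_1^6)K\eta/N\ll\eta/N$.
\end{proof}

\section{The long-time estimate}\label{sec:long}
We now prove Proposition \ref{long}. In this section the exponent in $N^C$ is always absolute, and $A$ is a constant much larger than all these exponents. The symbol $\lsm$ may hide a fixed power of $\log N$. It may depend on $A$ and on the constants chosen after $A$, but never on the level $j$. Such factors are absorbed by any positive power of $\eta$.

\subsection{Basic settings}
Extend $U$ to $t\in\R$ by $U(0)$ for $t<0$ and by $U(T)$ for $t>T$. Write
\[
\LL U=F(U)+f.
\]
On $[0,T]$ we have $f=R_1+R_2$, by Lemma \ref{flux} with $\la=N/128$. Elsewhere $f=\Delta U-F(U)$ is bounded in $L^2_x$ by $N$.

Let $Q_{\le\mu}$ be a smooth even multiplier in $\tau$ that equals $1$ for $|\tau|\le\mu$ and $0$ for $|\tau|\ge\mu+1$. For $10\le j\le2N^{0.69}$, put
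\[
\mu_j=j^{20/7}\ll N^2,\qquad Q_j=Q_{\le\mu_j},\qquad Q_j^\sharp=1-Q_{\le\mu_j-2}.
\]
Let $\Omega$ consist of eight equally spaced unit vectors. For $\om\in\Omega$, let $\Pi_{j,\om}$ be the product of a cutoff in $\tau$ and a cutoff in $\xi\cdot\om$, both with transitions of unit width, that equals $1$ on
\[
\mu_j\le-\tau\le N^4-\mu_j,\qquad0.9\sqrt{\mu_j}\le\xi\cdot\om\le N^2.
\]

An \emph{averaging operator} is the convolution in $(t,x)$ with a measure $\kappa$ such that $\int\jb z^{1000}d|\kappa|\lsm1$. Examples are $Q_j$, $\mu_j^{-1}\partial_tQ_j$, $Q_j^\sharp$ and $\Pi_{j,\om}$. The functions that we estimate have size at most $N^C$ on unit time intervals, and all our weights are moderate. Hence, for $L\ge1$ and each norm used below,
\begin{equation}\label{tail}
\|\kappa*G\|_I\lsm\|G\|_{I+[-L,L]}+N^CL^{-100}.
\end{equation}
We use this without comment. For polynomial bounds we take $L=1$. Otherwise $L$ is comparable to the time scale under consideration, and the last term is negligible. The tails of $f$ are measured in $L^1L^2\cap L^2$.

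Define $g$ and $g_{j,\om}$ by
\[
\LL g=P_{>1}f,\quad g(0)=P_{>1}U(0);\qquad\LL g_{j,\om}=\Pi_{j,\om}f,\quad g_{j,\om}(0)=(\Pi_{j,\om}U)(0).
\]
On $[0,T]$ we introduce the measure
\[
d\nu=\Big(\|R_1\|_1^2+\|R_2\|_1^2+\|R_2\|_1+\|P_{>N/8}\LL U\|_2^2+\|g\|_\I^2+\sum_{j,\om}\|g_{j,\om}\|_\I^2\Big)dt.
\]

\begin{lem}\label{nu}
We have $\nu([0,T])\le N^C$, and $g,g_{j,\om}$ are bounded by $N^C$ in $L^\I L^2([0,T])$.
\end{lem}
\begin{proof}
Interpolating between $L^\I L^2$, $L^{8/3}L^8$ and $L^{24}L^8$, we see from \eqref{boot} that $v$ is bounded in $L^7$ and in $L^{14}L^7$. With \eqref{R}, this bounds the first three terms. For the fourth, subtract $F(u_{\le N/128})$ from $F(u)$ and use Bernstein's inequality. The rest follows from the Strichartz estimates, as $\ell_{[0,T]}\le N$.
\end{proof}

\subsection{The slow part}
\begin{lem}\label{base}
There are constants $A'\ge10A$ and $\la_0$, and a function $w_0=P_{\le\la}Q_{\le\mu}U$ with spectrum in $|\tau|+|\xi|\le\la_0$, such that the following holds. Put
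\[
h=U-w_0,\qquad\varrho=[|w_0|^5],\qquad\|G\|_{Y(I)}=\|\varrho^{1/2}G\|_{L^2(I)}+N^{-10}\|G\|_{L^2L^\I(I)}.
\]
Then $\|h\|_{L^\I L^2(\R)}\lsm1$, and $\|h\|_{Y(I)}\le N^C$ for every $I\subset[0,T]$ with $|I|\le N^{21A'}$. If in addition the $2N^{A'}$-neighborhood of $I$ lies in $[0,T]$ and has $\nu$-measure at most $N^{-A'}$, then
\[
\|h\|_{Y(I)}\lsm\eta,\qquad\|h\|_{L^\I(I)}\le N^{-4A}.
\]
\end{lem}
\begin{proof}
\emph{Step 1: high spatial frequencies.} Fix $n$ with $\eta^{n/4}\le N^{-6A}$. For $0\le l\le n$, let $\Theta_l=N^{20A\cdot5^l}$, and define $A'$ by $N^{A'}=\Theta_n^4$. Suppose that $[t_*-N^{A'},t_*]\subset[0,T]$ has $\nu$-measure at most $N^{-A'}$. With $\la_{A'}$ from Lemma \ref{merge}, set
\[
I_l=[t_*-\Theta_l,t_*],\quad H_l=128^{n-l}C_1\la_{A'},\quad y_l=\|U_{>H_l}\|_{X(I_l)}+N^{-1}\|U_{>H_l}\|_{L^\I(I_l)}.
\]
Then $y_n\lsm1$. For $l<n$ write $U_{>H_l}=z+z'$, where $\LL z=P_{>H_l}F(U)$ and $z(\inf I_{l+1})=0$. We may replace $F(U)$ here by $F(U)-F(U_{\le H_{l+1}})=O((U^*)^6|U_{>H_{l+1}}|)$. By Lemma \ref{linear} and Bernstein's inequality, $z$ contributes $O(\eta^{1/4}y_{l+1})$ to $y_l$. The other part is
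\[
z'(t)=g_{>H_l}(t)-i\int_0^{\inf I_{l+1}}e^{i(t-t')\Delta}P_{>H_l}F(U(t'))\,dt'.
\]
H\"older's inequality gives, for any $W\ge0$,
\begin{equation}\label{holder}
\|W^6G\|_1\le\|W\|_8^4\,\|W^{5/2}G\|_2^{4/5}\|G\|_2^{1/5}.
\end{equation}
By Lemma \ref{merge}, $P_{>H_l}F(U)$ thus has $L^1$-norm $O(\Theta_{l+1}^{3/5})$ on every subinterval of $[0,T]$ of length at most $\Theta_{l+1}$. We apply the dispersive estimate and sum over such intervals, losing $\log T\le N$. For $g$ we use its equation and Sobolev's inequality in time. This gives
\[
\|z'\|_{L^\I(I_l)}\le N^C(N^{-A'/2}+\Theta_{l+1}^{-2/5})\le N^C\Theta_l^{-2}.
\]
Since $z'$ is bounded in $L^\I L^2$, interpolation gives $\|z'\|_{X(I_l)}\le N^C\Theta_l^{-1/2}$. Therefore $y_l\lsm N^{-6A}+\eta^{1/4}y_{l+1}$, and
\begin{equation}\label{small}
\|U_{>\la}(t_*)\|_\I\le N^{-5A}\qquad\text{for }\la\ge2H_0.
\end{equation}
By Lemmas \ref{merge} and \ref{linear}, we can fix a constant $\la\ge2H_0$ such that also
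\begin{equation}\label{smallflux}
\|(U^*)^{5/2}U_{>\la}\|_{L^2(I)}+\|U_{>\la}\|_{L^2L^\I(I)}\lsm\eta\qquad(I\subset[0,T],\ |I|\le N^{22A'}).
\end{equation}

\emph{Step 2: high temporal frequencies.} For $l\ge1$ let $w^l=P_{\le\la}Q_{\le10^l\la^2}U$. Inverting $\LL$ away from the paraboloid, we get
\[
U-w^l=U_{>\la}+\EE_l(F(U)+f),
\]
where $\EE_l$ has a bounded, rapidly decreasing kernel. It follows that $U-w^l$ is bounded in $L^\I L^2(\R)$, and so is $\nabla_{t,x}w^l$ by the equation. For $l\ge2$ we have $\EE_lF(w^{l-1})=0$ and $|F(U)-F(w^{l-1})|\le\eta|U-w^{l-1}|$. Iteration gives a positive averaging operator with
\begin{equation}\label{iter}
|U-w^l|\le\kappa*\Big(|U_{>\la}|+\sum_{l'\le l}|\EE_{l'}f|+\eta^{l-1}|U-w^1|\Big).
\end{equation}
Take $w_0=w^l$ with $\eta^{l-1}\le N^{-30A'}$. For $z'\in\R^3$, the function $w_0(\cdot-z')-U$ is $O(\jb{z'})$ in $L^\I L^2$ and $O(1)$ in $L^\I L^8$. Hence $\varrho\lsm|U|^5+\zeta$ with $\|\zeta\|_{L^\I L^1}\lsm1$. So \eqref{smallflux} gives $\|U_{>\la}\|_{Y(I)}\lsm\eta$, and the claims follow from \eqref{small} and \eqref{iter}.
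\end{proof}

The dual norm of $Y$ is
\[
\|G\|_{Y^*}=\inf_{G=G_1+G_3}\|\varrho^{-1/2}G_1\|_{L^2}+N^{10}\|G_3\|_{L^2L^1}.
\]
For band-limited $G$ we have $\|G\|_Y\lsm\|G\|_{L^2}\lsm\|G\|_{Y^*}$. We also set
\[
\|G\|_*=\sup\{\|GW\|_2:\|\nabla W\|_2+\|W\|_8\le1\}.
\]
By H\"older's inequality and \eqref{line}, in any orthonormal coordinates,
\begin{equation}\label{star}
\|G\|_*\le\|G\|_2^{3/4}\|G\|_\I^{1/4},\qquad\|G\|_*\lsm\|G\|_2^{3/5}\|G\|_{L^\I_{x_2}L^2_{x_1}}^{2/5}.
\end{equation}

Let $e^0=[\ee(w_0)]$. Since $w_0$ has bounded spectrum, $\ee(w_0)\lsm e^0$ and
\begin{equation}\label{weights}
|w_0|^5\lsm\varrho\lsm e^0_\om\lsm\eta^2.
\end{equation}
Given $\om\in\Omega$, take coordinates with $x_1=x\cdot\om$. Given a vertex in $[0,T]\times\R$, let $\Lambda$ act in $x_2$, and define
\[
\|G\|_{Z(I)}=\inf_{G=G_0+G_1}\|G_0\|_{L^1L^2(I)}+\|(e^0_\om)^{-1/2}\Lambda^{-1}G_1\|_{L^2(I)}.
\]
By \eqref{L1}, this norm obeys \eqref{tail}. From now on, $V$ denotes any monomial of degree six in $w_0,\bar w_0$.

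\begin{lem}\label{Z}
On each line $x_1={\rm const}$ we have $\|V\|_{W^{1,\I}\cap\dot H^{1/2}}\lsm\eta^{1/4}e^0_\om$. For band-limited $G$ and $I\subset[0,T]$,
\begin{equation}\label{VG}
\|VG\|_{Z(I)}\le N^C\min\big\{\|\jb{t-t_0}^{-1/2}w_0^2G\|_{L^2(I)},\ \|G\|_{L^2L^\I(I)}\big\}.
\end{equation}
\end{lem}
\begin{proof}
The $W^{1,\I}$ bound follows from \eqref{weights}. Also $\|V\|_{L^2_{x_2}}\lsm(e^0_\om)^{9/10}$ and $\|\partial_2V\|_{L^2_{x_2}}\lsm(e_\om^0)^{3/2}$, so the $\dot H^{1/2}$-norm is $O((e^0_\om)^{6/5})$.

The first bound in \eqref{VG} follows from \eqref{L3} and $\|w_0^4\|_{L^2_{x_2}}\lsm(e^0_\om)^{1/2}$. For the second, split $VG$ according to whether $|w_0|^4\le\jb{t-t_0}^{-1}$, and project both pieces to $|\xi_2|\lsm N$. Where this inequality holds, $V$ has $L^2_x$-norm $O(\jb{t-t_0}^{-1/2})$, and we put the piece in $L^1L^2$. Elsewhere $w_0^2$ has $L^2_x$-norm $O(\jb{t-t_0}^{1/2})$, and we argue as for the first bound. Here and below we use $\int_0^T\jb{t-t_0}^{-1}dt\le N$.
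\end{proof}

\subsection{The induction}
Choose a constant $j_0$ so large that $\sqrt{\mu_j}-\sqrt{\mu_{j-1}}\gg\la_0$ for $j\ge j_0$. Put
\[
h_{j_0}=h,\qquad h_j=(1-Q_j)U=(1-Q_j)h\quad(j>j_0),
\]
\[
L_j=2^jN^{20A'},\qquad b_j=2^{-j/6}N^{-A},\qquad I(t,L)=[t-L,t+L].
\]
A time $t$ is \emph{$j$-clean} if $I(t,100L_j)$ lies in $[0,T]$ and has $\nu$-measure at most $N^{-A'}$. This forces $j\le2N^{0.69}$. For such $t$, let
\[
d_j(t)=N^A\nu(I(t,100L_j))^{1/2}\le N^{-A}.
\]
If $t_*$ is $j$-clean and $i<j$, then every $t\in I(t_*,50L_j)$ is $i$-clean and $d_i(t)\le d_j(t_*)$.

\begin{prop}\label{induction}
Let $j\ge j_0$, let $t_*$ be $j$-clean, and put $d=d_j(t_*)$ and $m=\lfloor9j/10\rfloor$. Then
\begin{gather}
\|h_j\|_{Y(I(t_*,L_j))}\le\mu_j^{-1/2},\label{A}\\
\|h_j(t_*)\|_\I\le b_j+d,\qquad\|h_j(t_*)\|_*\le b_j^{1/3}+d^{1/4},\label{B}
\end{gather}
and for all $\om\in\Omega$, all vertices and all $V$,
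\begin{equation}\label{C}
\|V\Pi_{j,\om}U\|_{Z(I(t_*,L_m))}+\|V\Pi_{j,\om}\bar U\|_{Z(I(t_*,L_m))}\le N^{-A/10}(b_j+d).
\end{equation}
\end{prop}

For $j\le2j_0$ this follows from Lemma \ref{base}, \eqref{star} and \eqref{VG}, since $\|w_0^2G\|_2\le\|G\|_4$. In Sections \ref{sec:nonlinear}--\ref{sec:point} we assume the proposition at all levels below $j$ and prove it at level $j$.

We first record what \eqref{A} gives on arbitrary intervals.

\begin{lem}\label{whitney}
If \eqref{A} holds at all levels up to $i$, then for every $I\subset[0,T]$,
\[
\|h_i\|_{Y(I)}\le N^{A'}(1+|I|/L_i)^{1/2}.
\]
\end{lem}
\begin{proof}
By Lemma \ref{nu}, we can cut $[0,T]$ at $N^{A'+C}$ points, including $0$ and $T$, into intervals of $\nu$-measure at most $N^{-A'}$. A time at distance at least $100L_l$ from these points is $l$-clean. For $j_0\le l<i$, the times at distance between $100L_l$ and $200L_l$ are covered by $N^{A'+C}$ intervals $I(t,L_l)$ with $t$ $l$-clean. On each of them $h_i=(1-Q_i)h_l$ has norm at most $N^C$. For smaller distances use Lemma \ref{base}, and for larger ones use \eqref{A} at level $i$.
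\end{proof}

\subsection{Key nonlinear estimates}\label{sec:nonlinear}
Decompose
\[
U=w_0+\sum_{i=j_0}^{j-1}U_i,\qquad U_i=h_i-h_{i+1}=Q_{i+1}h_i\ \ (i\le j-2),\qquad U_{j-1}=h_{j-1}.
\]
A product of seven copies of $U$ or $\bar U$ is then a sum of at most $N^C$ monomials $a_1\cdots a_7$. Up to conjugation, $a_l=U_{i_l}$ for $l\le n$, where $i_1\ge\dots\ge i_n$, and $a_l=w_0$ for $l>n$. We call a monomial \emph{active} if its spectrum meets $|\tau|\ge\mu_j-2$.

By the choice of $j_0$, an active monomial with $n\le1$ has $n=1$ and $i_1=j-1$. Every active monomial satisfies
\[
j\le\Big(\sum_{l\le n}i_l^{20/7}\Big)^{7/20}+O(1).
\]
The norm on the right is convex. To bound it by a linear form on decreasing sequences, it is enough to test the sequences $(1,\dots,1,0,\dots,0)$. Since $n^{7/20}\le\min\{2,\frac43+\frac{n-2}5\}$ for $2\le n\le7$, we obtain for $n\ge2$
\begin{equation}\label{index}
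j\le i_1+\frac{i_2}3+\frac15\sum_{3\le l\le n}i_l+O(1),\qquad j\le i_1+i_2+O(1).
\end{equation}

\begin{lem}\label{product}
Let $j>j_0$ and let $t_*$ be $j$-clean. Let $\mathcal P$ be a product of seven factors, each obtained from $U$ or $\bar U$ by an averaging operator. Then
\[
\|Q_j^\sharp\mathcal P\|_{Y^*(I(t_*,10L_j))}\lsm\eta^{1/4}\mu_j^{-1/2}.
\]
\end{lem}
\begin{proof}
We expand as above. The averaging operators do not enlarge the spectra, and they preserve the bounds that we use. A monomial with $n=1$ is $O(\eta^{1/4}\varrho|a_1|)$, and \eqref{A} at level $j-1$ applies.

Let $n\ge2$. Cover $I(t_*,11L_j)$ by $O(2^{j-i_1})$ intervals $I'$ of length $L_{i_1}$. By \eqref{A} and \eqref{B},
\[
\|a_1\|_{Y(I')}\lsm1,\qquad\|a_l\|_{L^\I(I')}\lsm b_{i_l}+d(I')\quad(l\le n).
\]
Here $N^{-2A}d(I')^2$ is the $\nu$-measure of the $101L_{i_1}$-neighborhood of $I'$. These neighborhoods have bounded overlap, so $\sum d(I')^2\lsm N^{-2A}$. For $3\le l\le n$, write $|a_l|=|a_l|^{3/5}(|a_l|^2)^{1/5}$. On $I'$ we get
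\[
|a_2\cdots a_7|\lsm\Big(b_{i_2}\prod_{3\le l\le n}b_{i_l}^{3/5}+d(I')\Big)\Big(\varrho+\sum_{3\le l\le n}|a_l|^2\Big),
\]
as one sees by distinguishing whether $d(I')\le b_{i_2}$. Each $|a_l|^2$ in the sum is bounded in $L^\I L^1$. By \eqref{index},
\[
\|a_1\cdots a_7\|_{Y^*}^2\le N^C\Big(2^{j-i_1}b_{i_2}^2\prod_{3\le l\le n}b_{i_l}^{6/5}+\sum d(I')^2\Big)\le N^{C-2A}.\qedhere
\]
\end{proof}

Let $\QQ$ be the sum of the active monomials of $F(U)$ with $n\ge2$.

\begin{lem}\label{quadratic}
Let $t_*$ be $j$-clean and $d=d_j(t_*)$. On $I(t_*,10L_j)$, every monomial of $\QQ$ satisfies
\begin{equation}\label{triple}
\|a_1a_2a_3\|_{L^\I L^2}\le N^{-A/5}(b_j+d).
\end{equation}
The same bound holds for $U_iU_{i'}a_l$ whenever $i\ge i'$ and $j\le i+i'/3+O(1)$.
\end{lem}
\begin{proof}
If $n\ge3$, the left side is $\lsm(b_{i_1}+d)(b_{i_2}+d)\lsm N^{-A}(b_j+d)$ by \eqref{index}. The case $n=2$ is contained in the last claim. There \eqref{B} gives the bound $(b_i+d)(b_{i'}^{1/3}+d^{1/4})$. We have $b_ib_{i'}^{1/3}\lsm N^{-A/3}b_j$. Since $i\ge\frac34j-O(1)$, we also have $b_id^{1/4}\lsm N^{-A/4}b_j^{3/4}d^{1/4}$. The other terms are $O(N^{-A/4}d)$.
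\end{proof}

\begin{lem}\label{history}
Let $m=\lfloor9j/10\rfloor$. For every $I\subset[0,T]$ with $|I|\le L_m$,
\[
\|\Pi_{j,\om}F(U)\|_{L^1(I)}\le N^{3A'}L_m^{3/5}.
\]
\end{lem}
\begin{proof}
We use Lemma \ref{whitney}. For $n=1$, apply \eqref{holder}. For $n=2$, put $a_1$ in $L^2L^\I$ and the remaining product in $L^\I L^1$. Since $i_1\ge\frac34j-O(1)$, this gives
\[
N^{A'+C}L_m^{1/2}(1+2^{m-i_1})^{1/2}\le N^{A'+C}L_m^{3/5}.
\]
For $n\ge3$, put both $a_1$ and $a_2$ in $L^2L^\I$. By \eqref{index}, $(m-i_1)_++(m-i_2)_+\le m+O(1)$, so the result is at most $N^{2A'+C}L_m^{1/2}$.
\end{proof}

\subsection{The speed of the energy}
\begin{lem}\label{speed}
Let $t_*$ be $j$-clean and $j_0+2\le m<j$. Then $e^m=[\ee(Q_mU)]$ is transported with speed $2(\sqrt{\mu_m}+C)$ on $I(t_*,4L_m)$, where $C$ is absolute. Moreover, $e^0\lsm e^m$.
\end{lem}
\begin{proof}
Put $w=Q_mU$. Since $w_0$ is the convolution of $w$ with a fixed Schwartz function, $e^0\lsm e^m$. Clearly $\|e^m\|_{L^\I L^1}\lsm\eta^2$. We have $\LL w=F(w)+R$, where
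\[
R=R_0+Q_mf,\qquad R_0=Q_mF(U)-F(w).
\]
Hence $\partial_te^m+\nabla\cdot p=s$ with $p=-2[\re(\bar w_t\nabla w)]$ and $s=-2[\re(\bar w_tR)]$.

Multiply the equation by $\overline{iw_t}$ times a translate of $\phi^2$, and integrate by parts. Using $|w|\le1$, we find that $\alpha=[|w_t|^2]^{1/2}$ satisfies
\[
\alpha^2\le[|\nabla w_t|^2]^{1/2}[|\nabla w|^2]^{1/2}+\alpha\big(C(e^m)^{1/2}+[|R|^2]^{1/2}\big).
\]
The function $\phi\nabla w$ has spectrum in $|\tau|\le\mu_m+2$. So $[|\nabla w_t|^2]\le(\mu_m+C)^2[|\nabla w|^2]$ by Plancherel's theorem. It follows that
\[
|p|\le2\alpha(e^m)^{1/2}\le2(\sqrt{\mu_m}+C)e^m+[|R|^2].
\]

It remains to show that $\|R\|_{L^2}$ and $\|s\|_{L^1}$ are small. Write $R_0=F(U)-F(w)-(1-Q_m)F(U)$. The last term is small in $L^2$ by Lemma \ref{product} at level $m$. The difference is bounded by $(|w_0|+|h|+|Q_mh|)^6|h_m|$, which is small in $L^2$ by \eqref{A} and $\|h\|_\I\lsm N^{-A}$. The term $Q_mf$ is controlled by $\nu$.

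For the contribution of $R_0$ to $s$, split $w_t=\partial_tQ_mh_{m-1}+\partial_tQ_{m-1}U$. The first piece has $Y$-norm $O(\mu_m^{1/2})$ and spectrum in $|\tau|\ge\mu_{m-1}$. Under the average it meets only $Q^\sharp_{m-1}R_0$, so it contributes $O(\eta^{1/4})$ by Lemma \ref{product}. Against the second piece, $R_0$ may be replaced by
\[
F(U)-F(w)=h_mG_1+\bar h_mG_2,
\]
where $G_1,G_2$ are homogeneous polynomials of degree six in $U,w$ and their conjugates. The factor $h_m$ meets only $Q_m^\sharp(G_l\,\overline{\partial_tQ_{m-1}U})$. By \eqref{A} and Lemma \ref{product}, this contributes $\lsm\mu_m^{-1/2}\cdot\mu_m\cdot\eta^{1/4}\mu_m^{-1/2}=\eta^{1/4}$.

Finally, $\bar w_tQ_mR_2$ has $L^1$-norm at most $N^{C-A'}$. The term $Q_mR_1$ meets only $P_{>N/4}w_t$. Since $\mu_m\ll N^2$, this function is obtained from $P_{>N/8}\LL U$ by an averaging operator. So this term also contributes at most $N^{C-A'}$.
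\end{proof}

\begin{proof}[Proof of \eqref{A}]
By Lemma \ref{product} and the definition of $\nu$, the source $\LL h_j=(1-Q_j)(F(U)+f)$ has norm $O(\eta^{1/4}\mu_j^{-1/2})$ in $Y^*(I(t_*,2L_j))$, apart from a negligible tail. Decompose $h_j$ into unit frequency squares.

If $|n|\ge\sqrt{\mu_j}-10$, apply Corollary \ref{duhamel} to $P_nh_j$, with $\om=n/|n|$ and the density $e^{j-1}$. This is allowed by Lemma \ref{speed} and the choice of $j_0$, and we have $\varrho\lsm e^{j-1}_\om$. By \eqref{basic}, the initial values have $\ell^2L^2$-norm $O(\eta\mu_j^{-1/2})$. We sum the weighted norms by \eqref{orth}. For the $L^2L^\I$ and $L^2L^1$ norms, the factor $N^{10}$ absorbs the number of squares and the powers of $\ell_I$.

On the remaining squares, $|\tau+|\xi|^2|\ge\sqrt{\mu_j}\ge|\xi|$ for $|\tau|\ge\mu_j-1$. There $\LL$ is inverted by a multiplier with bounded derivatives, which acts on $L^2$. Altogether,
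\[
\|h_j\|_{Y(I(t_*,L_j))}\lsm\eta^{1/4}\mu_j^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Pointwise decay}\label{sec:point}
\begin{proof}[Proof of \eqref{B} and \eqref{C}]
Let $m=\lfloor9j/10\rfloor$, $I=I(t_*,L_m)$, $t_1=t_*-2L_m$ and $\ep=N^{-A/10}(b_j+d)$. Fix $\om\in\Omega$ and a vertex, and write $\Pi_j=\Pi_{j,\om}$. By the choice of $j_0$,
\begin{equation}\label{expand}
\Pi_jF(U)=\Pi_j\big(4|w_0|^6\,\Pi_{j-1}U+3|w_0|^4w_0^2\,\Pi_{j-1}\bar U+\QQ\big).
\end{equation}
We split $\Pi_jU=g_{j,\om}+z'+z$, where
\[
z'(t)=-i\int_0^{t_1}e^{i(t-t')\Delta}\Pi_jF(U)\,dt',\qquad z(t)=-i\int_{t_1}^te^{i(t-t')\Delta}\Pi_jF(U)\,dt'.
\]
All three pieces are bounded by $N^C$ in $L^\I L^2$, by Lemma \ref{nu} and because $z'$ is the free wave equal to $\Pi_jU-g_{j,\om}$ at $t_1$.

\emph{Step 1: the data and the distant past.} By the definition of $\nu$ and Sobolev's inequality in time,
\begin{equation}\label{gj}
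\|g_{j,\om}\|_{L^2L^\I(I)}+\|g_{j,\om}\|_{L^\I(I)}\le N^{C-A}(d+b_j^2).
\end{equation}
By the dispersive estimate and Lemma \ref{history},
\begin{equation}\label{old}
\|z'\|_{L^\I(I)}\le N^{4A'}L_m^{-2/5}\le N^{-2A}b_j^2.
\end{equation}
Hence \eqref{VG} gives $\|V(g_{j,\om}+z')\|_{Z(I)}\le N^{C-A}(b_j+d)$.

\emph{Step 2: the recent past.} We claim that
\begin{equation}\label{recent}
\|\Lambda^{-1}z\|_{L^\I L^2(I)}+\mu_j^{1/4}\|(e_\om^m)^{1/2}\Lambda^{-1}z\|_{L^2(I)}\lsm\ep.
\end{equation}
Since $\sqrt{\mu_m}\le0.87\sqrt{\mu_j}$, Lemma \ref{smoothing} applies to $\Lambda^{-1}z$ with the density $e^m$ and $\gamma\sim\sqrt{\mu_j}$. It therefore suffices to bound the terms in \eqref{expand} by $O(\ep)$ on $I(t_*,3L_m)$, in the norm $Z$ with $e^m$ in place of $e^0$. For the two linear terms, this is \eqref{C} at level $j-1$.

Consider a monomial of $\QQ$ with $n\le3$ or $i_4\le m-2$. Each of $a_4,\dots,a_7$ is the convolution of $Q_mU$ with a kernel bounded by $N^C\phi^2$. Thus $|a_4\cdots a_7|\le N^C(e^m)^{1/2}$, and
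\[
\|a_1\cdots a_7\|_{L^1_{x_2}}\le N^C(e^m_\om)^{1/2}\|a_1a_2a_3\|_{L^2_{x_2}}.
\]
By \eqref{L3} and \eqref{triple}, this monomial contributes at most $N^{C-A/5}(b_j+d)$. In the remaining case $i_4\ge m-1$, we use \eqref{A} and the last claim of Lemma \ref{quadratic}:
\[
\|a_1\cdots a_7\|_{L^1L^2}\le\|a_1\|_{L^2L^\I}\|a_2\|_{L^2L^\I}\|a_3a_4a_5\|_{L^\I L^2}\le N^{C-A/5}(b_j+d).
\]
This proves \eqref{recent}.

\emph{Step 3: proof of \eqref{C}.} If $|t_0-t_*|\ge L_j^{10}$, the first bound in \eqref{VG} shows that the left side of \eqref{C} is at most $N^CL_j^{-4}$. Otherwise $\log(2+|t-t_0|)\lsm j\le\sqrt{\mu_j}$ on $I$. Then \eqref{L2}, Lemma \ref{Z} and \eqref{recent} give
\[
\|Vz\|_{Z(I)}\lsm\eta^{1/4}\mu_j^{1/4}\|(e^0_\om)^{1/2}\Lambda^{-1}z\|_{L^2(I)}\lsm\eta^{1/4}\ep.
\]
With Step 1, this handles $V\Pi_jU$.

The equation for $\bar U$ has symbol $\tau-|\xi|^2$, which is elliptic on the support of $\Pi_j$. So $\Pi_j\bar U=\mu_j^{-1}\EE\Pi_j(\overline{F(U)}+\bar f)$ with an averaging operator $\EE$. Expand $\Pi_j\overline{F(U)}$ as in \eqref{expand}. The linear terms are $O(\ep)$ in $Z$, and multiplication by $V$ has norm $O(\eta^{1/4}\mu_j^{1/4})$ on $Z(I)$. The terms $\bar\QQ$ and $\bar f$ contribute at most $N^{C-A/5}(b_j+d)$, by \eqref{VG} and \eqref{triple}. This proves \eqref{C}.

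\emph{Step 4: proof of \eqref{B}.} Use \eqref{recent} for all vertices with $t_0\in I$. The second part of \eqref{L3} gives
\[
\sup_{t\in I}\|z(t)\|_{L^\I_{x_2}L^2_{x_1}}\le N^C\ep.
\]
Together with Bernstein's inequality, \eqref{star}, \eqref{gj} and \eqref{old}, this shows that on $I$
\begin{equation}\label{onshell}
\|\Pi_{j,\om}U\|_\I\le N^{-1}(b_j+d),\qquad\|\Pi_{j,\om}U\|_*\le N^{-1}(b_j^{1/3}+d^{1/4}).
\end{equation}
Since $\cos\frac\pi8>0.9$, there is a smooth, parabolically homogeneous partition $1=\chi_0+\sum_{\om\in\Omega}\chi_\om$ of $\R^3\setminus\{0\}$ such that $\chi_0$ vanishes near the paraboloid and $\chi_\om$ is supported where $\tau<0$ and $\xi\cdot\om\ge0.9|\tau|^{1/2}$. On band-limited functions $\chi_\om(D)(1-Q_j)$ is an averaging operator, and
\[
\chi_\om(D)h_j=\chi_\om(D)(1-Q_j)\Pi_{j,\om}U.
\]
These pieces are controlled by \eqref{onshell}.

Finally, $\chi_0(D)h_j=\EE(1-Q_j)(F'(w_0)h_{j-1}+\QQ+f)$. Here $\EE$ is an averaging operator with symbol $O(\jb\tau^{-1})$, so it also maps $L^2$ to $L^\I L^2$. By \eqref{B} at level $j-1$, the linear term contributes $O(\eta)$ times the right sides of \eqref{B}. The other two terms are at most $N^{C-A/5}(b_j+d)$ in $L^2_x$, and hence in both norms by Bernstein's inequality. This proves \eqref{B}, and with it Proposition \ref{induction}.
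\end{proof}

\subsection{From temporal to spatial frequency}\label{sec:space}
\begin{lem}\label{elliptic}
If $j\ge j_0$ and $t_*$ is $j$-clean, then $\|U_{>\la_*}\|_{Y(I(t_*,L_j))}\le N^C$.
\end{lem}
\begin{proof}
Let $\chi$ be the multiplier given by a smooth function of $|\xi|^2/\jb\tau$ that equals $1$ on $[0,2]$ and $0$ on $[4,\I)$. It is an averaging operator on band-limited functions, and
\[
U=\chi U+\EE(F(U)+f)
\]
with a fixed averaging operator $\EE$. In this proof $U_i=h_i-h_{i+1}$ for all $j_0\le i<j$. Let $S_i=\{t\in\R:\|\chi U_i(t)\|_\I\le Nb_i\}$, and write $\chi U=q+r+\chi h_j$ with
\[
q=\chi w_0+\sum_i\mathbf 1_{S_i}\chi U_i,\qquad r=\sum_i\mathbf 1_{\R\setminus S_i}\chi U_i.
\]

Put $\sigma=N^{-0.3}$. Let $\mathcal A$ be the algebra of bounded functions on $\R\times\{|\im x|<\sigma\}$ that are holomorphic in $x$, with the conjugation $z\mapsto\overline{z(t,\bar x)}$. The function $\chi U_i$ has spectrum in $|\xi|\le C\sqrt{\mu_i}$, and $\sigma\sqrt{\mu_i}=\sigma i^{3/7}\cdot i=o(i)$. Therefore
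\[
\|q\|_{\mathcal A}+\|r\|_{L^\I(\R)}\lsm\eta^{1/4},\qquad\|r\|_{\mathcal A}\le\exp(N^{0.69}).
\]
By contraction in $\mathcal A$, we solve
\[
z=q+\EE F(z),\qquad z'=r+\EE(F'(z)z').
\]
Since $\sigma\la_*\sim N^{0.695}$, analyticity gives $|P_{>\la_*}(z+z')|\le\exp(-N^{0.692})$. The remainder $z''=U-z-z'$ satisfies
\[
z''=\chi h_j+\EE f+\EE\big(F(U)-F(z)-F'(z)z'\big).
\]
For real $x$, the last bracket is at most $\eta(|z''|+|z'|^2)$. Summing the Neumann series for $z'$ and $z''$, we find a positive averaging operator such that
\[
|z''|\le\kappa*(|\chi h_j|+|\EE f|+|r|^2).
\]

Let $t\in I(t_*,3L_j)$ and $\tilde d_i(t)=\sup_{I(t,L_i)}d_i$. By \eqref{B}, $\|\chi U_i(t)\|_\I\lsm\tilde d_i(t)$ for $t\notin S_i$. Since $\tilde d_i$ increases with $i$,
\[
|r|^2\lsm N\sum_i\tilde d_i\,|\chi U_i|.
\]
We apply \eqref{A} to the $i$-th term on intervals of length $L_i$, and sum the squares as in Lemma \ref{product}. This gives $\||r|^2\|_Y\le1$. Hence $\|z''\|_{Y(I(t_*,L_j))}\le N^C$. Finally,
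\[
|U_{>\la_*}|\le|P_{>\la_*}z''|+\min\{|U_{>\la_*}|,\exp(-N^{0.692})\}.
\]
The last term is bounded in $L^\I L^2$. By interpolation and $L_j\le\exp(N^{0.69})$, its $Y$-norm is at most $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{long}]
Cover $[0,T]$ as in Lemma \ref{whitney}, now using all levels. Lemmas \ref{base} and \ref{elliptic} give $\|U_{>\la_*}\|_{Y([0,T])}\le N^{A'}$. We have $(U^*)^5\lsm\varrho+(h^*)^5$ and $\|h^*\|_{L^\I L^5}\le N^C$. Also $L^2L^\I\cap L^\I L^2\subset L^{8/3}L^8$. Hence $\|U_{>\la_*}\|_{X([0,T])}\le N^{A'+C}$. The projections $P_{>H}$ are bounded on $X$, and $v$ is controlled by \eqref{boot}. The proposition follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:end}
By time reversal, we only consider $t\ge0$.

\subsection{Global well-posedness}
The numbers
\[
c_k=\int\min\big\{(2^{-k}|\xi|)^{2/3},(2^k/|\xi|)^{4/3}\big\}\,|\xi|^{4/3}|\widehat{u_0}(\xi)|^2\,d\xi
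\]
are summable, so $c_k\le1/k$ for infinitely many $k$. For such a $k$, take a dyadic $N$ with $N^{0.68}\sim k$. Let $\theta=N2^{-k}$ and $\varphi(x)=\theta^{1/3}u_0(\theta x)$. Then
\[
\|\nabla\varphi_{\le N}\|_2^2+N^2\|\varphi_{>N}\|_2^2\lsm N^{2/3}c_k\lsm N^{-1/75}.
\]
The potential energy is controlled by $\|G\|_8^8\lsm\|G\|_6^6\|\nabla G\|_2^2$ and $\dot H^{2/3}\subset L^6$. Moreover, $\|\varphi_{>N}\|_{\dot H^{2/3}}\to0$ as $k\to\I$. So for large $k$, the data $\varphi^n=P_{>1/n}P_{\le n}\varphi\in H^\I$ satisfy \eqref{data} for all $n$.

Let $u^n$ be the corresponding solutions, and let $T=\exp(N^{0.69})$. Proposition \ref{apriori} bounds $u^n$ in $L^{24}L^8([0,T])$ uniformly in $n$. By Lemma \ref{local}, the solution with datum $\varphi$ exists on $[0,T]$. Thus $u$ exists up to the time $\theta^2T$, which tends to infinity with $k$.

\subsection{Scattering}
Suppose that also $u_0\in L^2$. We follow the classical scheme of Morawetz and Strauss \cite{MS}. For large $k$ we have $\|\varphi\|_2\le2^k$. Put $y(t)=\|u^n(t)\|_8$. Proposition \ref{apriori} and Lemma \ref{morawetz} give $\int_0^Ty^4\lsm2^{4k}$. Since $y\lsm1+\|u^n_{>N}\|_8$, it follows that
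\[
\int_0^T(y^7+y^{24})\,dt\lsm2^{4k}.
\]
Hence there is $t_1\in[T/2,T]$ such that the integral of $y^{24}$ over $[t_1-\sqrt T,t_1]$ is $O(2^{4k}T^{-1/2})$. By the dispersive estimate,
\[
y(t)\lsm\|e^{it\Delta}\varphi\|_8+\int_0^t(t-t')^{-3/4}y(t')^7\,dt'.
\]
We take the norm in $L^{24}([t_1,t_2])$. We use Minkowski's inequality for $t'\le t_1-\sqrt T$, and the Hardy--Littlewood--Sobolev inequality for later $t'$. This yields
\[
\|y\|_{L^{24}([t_1,t_2])}\lsm\|e^{it\Delta}u_0\|_{L^{24}L^8([\theta^2T/2,\I))}+2^{4k}T^{-1/8}+\|y\|_{L^{24}([t_1,t_2])}^7.
\]
The first two terms on the right tend to zero as $k\to\I$. We fix $k$ large. A continuity argument then gives $\|y\|_{L^{24}([t_1,\I))}\le1$. So $u^n$ is bounded in $L^{24}L^8([0,\I))$ uniformly in $n$. Letting $n\to\I$ and undoing the scaling, we obtain $u\in L^{24}L^8([0,\I))$. By Lemma \ref{local}, $u$ scatters in $H^{2/3}$. \qed

\begin{thebibliography}{99}
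\bibitem{BM} J. Bedrossian and N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, Publ. Math. IH\'ES 122 (2015).

\bibitem{Bou98} J. Bourgain, Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity, Int. Math. Res. Not. (1998).

\bibitem{Bou00} J. Bourgain, Problems in Hamiltonian PDE's, Geom. Funct. Anal., Special Volume (2000).

\bibitem{CW} T. Cazenave and F. Weissler, The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$, Nonlinear Anal. 14 (1990).

\bibitem{CSSWZ} M. Chen, J. Shen, Q. Su, Y. Wu and Z. Zhao, Scattering for the radial defocusing cubic Schr\"odinger equation in $\dot H^{1/2}(\R^3)$, arXiv:2612.50887.

\bibitem{CGT} J. Colliander, M. Grillakis and N. Tzirakis, Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations, Comm. Pure Appl. Math. 62 (2009).

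\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation, Math. Res. Lett. 9 (2002).

\bibitem{Dod} B. Dodson, Global well-posedness and scattering for nonlinear Schr\"odinger equations with algebraic nonlinearity when $d=2,3$ and $u_0$ is radial, Camb. J. Math. 7 (2019).

\bibitem{GOV} J. Ginibre, T. Ozawa and G. Velo, On the existence of the wave operators for a class of nonlinear Schr\"odinger equations, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 60 (1994).

\bibitem{KM} C. Kenig and F. Merle, Scattering for $\dot H^{1/2}$ bounded solutions to the cubic, defocusing NLS in 3 dimensions, Trans. Amer. Math. Soc. 362 (2010).

\bibitem{MS} C. Morawetz and W. Strauss, Decay and scattering of solutions of a nonlinear relativistic wave equation, Comm. Pure Appl. Math. 25 (1972).

\bibitem{Nak} K. Nakanishi, Energy scattering for nonlinear Klein--Gordon and Schr\"odinger equations in spatial dimensions 1 and 2, J. Funct. Anal. 169 (1999).

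\bibitem{PV} F. Planchon and L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{SZ} Q. Su and Z. Zhao, Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>\frac12$, arXiv:2609.24830.

\bibitem{Tao} T. Tao, Nonlinear Dispersive Equations: Local and Global Analysis, CBMS 106, Amer. Math. Soc., 2006.

\bibitem{Wang} J. Wang, Global well-posedness and scattering for defocusing nonlinear Schr\"odinger equations on $\R^2$ at almost critical regularity, arXiv:2612.17276.

\bibitem{Yu} X. Yu, Global well-posedness and scattering for the defocusing $\dot H^{1/2}$-critical nonlinear Schr\"odinger equation in $\R^2$, Anal. PDE 14 (2021).
\end{thebibliography}

\end{document}
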